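\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\D}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D}^{\mathrm b}}
\newcommand{\Kb}{\mathsf{K}^{\mathrm b}}
\newcommand{\Lot}{\otimes^{\mathrm L}}
\newcommand{\loc}{\rightsquigarrow}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\thick}{\mathsf{thick}}
\DeclareMathOperator{\Loc}{\mathsf{Loc}}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\QCoh}{\mathsf{QCoh}}
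\DeclareMathOperator{\fmod}{\mathsf{mod}}
\DeclareMathOperator{\proj}{\mathsf{proj}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title[A Beilinson theorem]
{A Beilinson theorem for every smooth projective scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Finite dimensional algebra, smooth projective scheme, derived
category, finiteness obstruction, Auslander-Reiten sequence}

\subjclass[2020]{14F08, 16E35, 16E45, 16G70}

\begin{abstract}
Every smooth projective scheme $X$ over a field carries a vector bundle
$\cT$, acted on by a finite dimensional algebra $\Lambda$, for which
\[
  \RHom(\cT,-) : \Db(\coh X) \longrightarrow \Db(\fmod \Lambda)
\]
is fully faithful. The image is the perpendicular category of one perfect
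complex. More generally, every dg category of finite type is, up to direct
summands, a quotient of some $\Kb(\proj\Lambda)$ by one object.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The homological algebra of any smooth projective scheme is part of the
homological algebra of a finite dimensional algebra. Namely, if $X$ is smooth
and projective over a field $k$, then theorem \ref{thm:main} provides a finite
dimensional $k$-algebra $\Lambda$ and a vector bundle $\cT$ with a right
$\Lambda$-action such that
\begin{equation}
\label{equ:main}
  \RHom(\cT,-) : \D(\QCoh X) \longrightarrow \D(\Lambda)
\end{equation}
is fully faithful. Its image consists of the complexes $M$ with
$\RHom_\Lambda(K,M)=0$, for one bounded complex $K$ of finitely generated
projective modules. The algebra $\Lambda$ is an ordinary one, with no
differential and no higher products, and $k$ is arbitrary.

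It follows that the stack of $0$-regular sheaves on $X$ is open in the stack
of modules over a single finite dimensional algebra, with the same $\Ext$
groups in all degrees; see corollary \ref{cor:moduli}. There is also a
consequence for Auslander-Reiten theory. For $X$ of dimension $d\geq 1$ and an
indecomposable coherent sheaf $\cC$, J\o rgensen \cite[thm.\ 3.2]{J} found an
Auslander-Reiten sequence
\[
  0 \rightarrow \Sigma^{d-1}(\cC\otimes\omega) \longrightarrow \cB
    \longrightarrow \cC \rightarrow 0,
\]
where $\Sigma$ denotes cosyzygy and $\omega$ is the dualizing sheaf. Beyond
curves, this sequence leaves the category of coherent sheaves. Corollary
\ref{cor:AR} realizes the same formula, in every dimension, in an exact
category of finite dimensional modules.

For projective space, \eqref{equ:main} can be taken to be Beilinson's
equivalence \cite{Bei}, and any tilting bundle gives an equivalence of this
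kind. But if $\Lambda$ has finite global dimension, then full faithfulness
forces $K_0(X)$ to be finitely generated (remark \ref{rmk:gldim}), and this
already excludes complex curves of positive genus. For general $X$,
\'Alvarez-C\'onsul and King \cite{AK} embed regular sheaves into Kronecker
modules, preserving $\Hom$, and Ciocan-Fontanine and Kapranov \cite{CK}
approximate $\Ext$ by truncating graded modules over the coordinate ring. The
algebras behind both constructions have finite global dimension. The point of
theorem \ref{thm:main} is that no obstruction remains once infinite global
dimension is allowed.

The theorem comes from a result on dg algebras. In ring theory, every finitely
presented algebra is Morita equivalent to a universal localization of a finite
dimensional one \cite{NRS}, but such a localization need not preserve higher
$\Ext$ groups. In the derived setting, Efimov \cite{E1} showed that a dg
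category of finite type need not be a quotient of a smooth and proper one. He
also showed \cite{E2} that the class of the diagonal in $K_0$ gives an
obstruction, analogous to Wall's, to being a quotient of a category with a
full exceptional collection. In contrast, theorem \ref{thm:dg} says that
\emph{every} dg category of finite type is a quotient of some
$\Kb(\proj\Lambda)$ by one object, up to direct summands.

The proof rests on lemma \ref{lem:lift}. The obstruction to lifting a perfect
object through a localization lies in $K_0$. The lemma avoids it by using an
infinite lift, whose periodic tail is supplied by a fixed four dimensional
algebra. The other ingredients are gluing as in \cite{KL}, Mather's mapping
torus trick \cite{M}, and silting mutation \cite{AI}. The strategy of passing
from finite cell algebras to their retracts follows \cite{E2}, but no result
of that paper is used.

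\section{Localization and gluing}

Algebras and functors are $k$-linear, modules are left modules, and gradings
are cohomological. An unadorned tensor product of algebras or modules is over
$k$. The derived category $\D(A)$ of a dg algebra is taken with its
enhancement as a $k$-linear stable $\infty$-category, so categories of
diagrams are meant in the homotopy coherent sense. Colimit preserving functors
$\D(A)\to\D(B)$ are identified with $B$-$A$-bimodules \cite{To}. The compact
objects of $\D(A)$ form $\per A$, and $A$ is \emph{smooth} if it is a perfect
bimodule over itself.

For $K$ in $\per B$, put $K^\perp=\{M\in\D(B)\mid\RHom_B(K,M)=0\}$. Write
\[
  B\loc A
\]
if $\D(A)$ is equivalent to $K^\perp$ for some such $K$. The resulting
embedding $R:\D(A)\to\D(B)$ preserves colimits and has a left adjoint $L$,
called a \emph{finite localization}. Equivalently, a finite localization is a
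functor with a fully faithful right adjoint whose kernel is the localizing
subcategory $\Loc(K)$ generated by one perfect module.

By \cite[thm.\ 2.1]{N}, such an $L$ identifies $\per A$ with the idempotent
completion of $\per B/\thick(K)$. Together with \cite[thm.\ 2.1]{Th}, this
gives:
\begin{equation}
\label{equ:Thomason}
  \begin{array}{c}
  \text{if $M\in\per A$ has class $0$ in $K_0(\per A)$,}\\
  \text{then $M\cong LM'$ for some $M'\in\per B$.}
  \end{array}
\end{equation}
In particular, $M\oplus M[1]$ lifts for each perfect $M$.

\begin{Lemma}
\label{lem:formal}
\begin{enumerate}
\item[(i)] If $B\loc A$ and $A\loc A'$, then $B\loc A'$.
\item[(ii)] A finite localization $L:\D(B)\to\D(A)$ induces a finite
localization $\D(B\otimes E)\to\D(A\otimes E)$ for each dg algebra $E$.
\item[(iii)] Let $L_i:\D(B_i)\to\D(A_i)$ be finite localizations with right
adjoints $R_i$, for $i=1,2$. Then $N'\mapsto L_2N'R_1$ is a finite
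localization
\[
  \D(B_2\otimes B_1^{\op})\longrightarrow\D(A_2\otimes A_1^{\op}).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $K\in\per B$ and $K'\in\per A$ define the two localizations, and lift
$K'\oplus K'[1]$ to $K''\in\per B$. The composite embedding has image
$(K\oplus K'')^\perp$.

(ii) The adjoint bimodule functors $L$ and $R$ apply to modules with an
additional action of $E$. The counit remains invertible, and the unit is
invertible precisely on $(K\otimes E)^\perp$.

(iii) The right adjoint is $N\mapsto R_2NL_1$, and it is fully faithful since
$L_iR_i\cong\id$. If $K_i$ defines $L_i$, then its image consists of the
functors $N'$ which take values in $K_2^\perp$ and annihilate $K_1$. This is
the perpendicular category of the perfect bimodule
$(K_2\otimes B_1)\oplus(B_2\otimes\RHom_{B_1}(K_1,B_1))$.
\end{proof}

For an $A_2$-$A_1$-bimodule $N$, consider the dg algebra
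\[
  G(N)=\begin{pmatrix}A_1&0\\N&A_2\end{pmatrix}.
\]
Its derived category is the category of triples
$(M_1,M_2,N\Lot_{A_1}M_1\to M_2)$ with $M_i$ in $\D(A_i)$. Shifting $M_2$
shows that $\D(G(N))\simeq\D(G(N[n]))$ for all $n$.

\begin{Lemma}
\label{lem:glue}
In the situation of lemma \ref{lem:formal}(iii), if $N\cong L_2N'R_1$, then
$G(N')\loc G(N)$.
\end{Lemma}

\begin{proof}
Let $e_1,e_2$ be the diagonal idempotents of $G(N')$, and let $K$ be the sum
of the two perfect modules $G(N')e_i\Lot_{B_i}K_i$. Then $K^\perp$ consists of
the triples with $M_i\in K_i^\perp$, that is, $M_i\cong R_iY_i$ with
$Y_i\in\D(A_i)$. By adjunction, a morphism $N'R_1Y_1\to R_2Y_2$ is the same as
a morphism $NY_1\to Y_2$. Hence $K^\perp\simeq\D(G(N))$.
\end{proof}

The next lemma is the dg form of a familiar fact on stratifying ideals; cf.\
\cite{CPS}.

\begin{Lemma}
\label{lem:idempotent}
Let $e$ be an idempotent cycle of degree $0$ in a dg algebra $B$, and suppose
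that $Be\Lot_{eBe}eB\to BeB$ is a quasi-isomorphism. Then extension of scalars
to $Q=B/BeB$ is a finite localization.
\end{Lemma}

\begin{proof}
For each $M$ there is a triangle
$Be\Lot_{eBe}eM\to M\to Q\Lot_BM\to$. Since $eQ=0$, the second arrow is
invertible if and only if $eM$ is acyclic. This holds for all $Q$-modules, so
restriction from $Q$ to $B$ is fully faithful with image $(Be)^\perp$.
\end{proof}

\section{A lemma on periodic lifting}

Call a dg algebra \emph{small} if it is finite dimensional and concentrated in
degrees $\leq 0$. Over a small dg algebra, a module with finite dimensional
total cohomology is quasi-isomorphic to a finite dimensional module, which can
be chosen in degrees $\leq 0$ if its cohomology lies there. To see this,
truncate a semi-free resolution which is bounded above and finite dimensional
in each degree.

Call a dg algebra $A$ \emph{compactifiable} if $B\loc A$ for some small $B$.
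No smoothness is asked of $B$.

Let $Z$ be the path algebra of the quiver $1\rightleftarrows 2$ modulo all
paths of length two. Let $S$ and $S'$ be the simple left and right modules at
the vertex $1$.

\begin{Lemma}
\label{lem:lift}
Let $B$ be small, let $L:\D(B)\to\D(A)$ be a finite localization, and let $M$
be any perfect $A$-module. Then there is a finite dimensional dg
$B\otimes Z$-module $Y$ with
\[
  L(S'\Lot_ZY)\cong M.
\]
\end{Lemma}

\begin{proof}
The minimal projective resolution of $S$ is
\[
  P=(\cdots\to Ze_2\to Ze_1\to Ze_2\to Ze_1).
\]
Periodicity gives a chain map $u:P\to P$ of degree $2$, which is zero on $P^0$
and $P^{-1}$ and is the identity on the other terms. This makes $P$ a dg
module over $Z\otimes E$, where $E=k[u]$ with $|u|=2$.

The map $u$ is surjective, and its kernel is $W=(Ze_2\to Ze_1)$. Since the
$E$-module $k$ is the cone of $u:E[-2]\to E$, it follows that
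$P\Lot_Ek[1]\cong W$. Hence
\begin{equation}
\label{equ:one}
  S'\Lot_ZP\Lot_Ek[1]\cong S'\otimes_ZW=k.
\end{equation}

Now $M\otimes k$ is the cone of a map $(M\otimes E)[-2]\to M\otimes E$ of
perfect $A\otimes E$-modules. The shift is even, so $M\otimes k$ has class $0$
in $K_0$. By lemma \ref{lem:formal}(ii) and \eqref{equ:Thomason}, there is a
perfect $B\otimes E$-module $Y_0$ with $LY_0\cong M\otimes k[1]$ over
$A\otimes E$.

Set $Y=P\Lot_EY_0$. This belongs to the thick subcategory of $\D(B\otimes Z)$
generated by $B\otimes P\cong B\otimes S$. So it has finite dimensional total
cohomology, and can be replaced by a finite dimensional module. The functor
$L$ is given by an $A$-$B$-bimodule, so commutes with the tensor products over
$Z$ and $E$. Therefore \eqref{equ:one} gives
\[
  L(S'\Lot_ZY)\cong S'\Lot_ZP\Lot_E(M\otimes k[1])\cong M. \qedhere
\]
\end{proof}

The lift $S'\Lot_ZY$ is usually unbounded. It can nevertheless be used for
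gluing, at the price of inserting a copy of $Z$.

\begin{Proposition}
\label{pro:glue}
If $A_1$ and $A_2$ are compactifiable and $N$ is in
$\per(A_2\otimes A_1^{\op})$, then $G(N)$ is compactifiable.
\end{Proposition}

\begin{proof}
Choose small $B_i$ with $B_i\loc A_i$. Lemmas \ref{lem:formal}(iii) and
\ref{lem:lift} give $N\cong L_2N'R_1$, where $N'=S'\Lot_ZY$ and $Y$ is a finite
dimensional $(B_2\otimes Z)$-$B_1$-bimodule. By lemmas \ref{lem:glue} and
\ref{lem:formal}(i), it is enough to show that $G(N'[n])$ is compactifiable
for some $n$. So we may shift $Y$ into degrees $\leq 0$.

Put $\Gamma=B_2\otimes Z$, and let $V$ be the $B_2$-$\Gamma$-bimodule
$B_2\otimes S'$. Choose a semi-free bimodule resolution $\widetilde Y\to Y$.
Then $T=V\otimes_\Gamma\widetilde Y$ represents $N'$. Consider
\[
  \widetilde B=\begin{pmatrix}
     B_1&0&0\\ \widetilde Y&\Gamma&0\\ \cone(\id_T)&V&B_2\end{pmatrix},
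  \qquad
  B=\begin{pmatrix}B_1&0&0\\ Y&\Gamma&0\\ 0&V&B_2\end{pmatrix},
\]
where the product of $V$ and $\widetilde Y$ is given by the inclusion
$T\to\cone(\id_T)$. The dg algebra $B$ is small, and the evident map
$\widetilde B\to B$ is a quasi-isomorphism.

Let $e$ be the middle idempotent of $\widetilde B$. The $\Gamma$-module
$e\widetilde B=\widetilde Y\oplus\Gamma$ is K-projective, so
\[
  \widetilde Be\Lot_\Gamma e\widetilde B
  =\widetilde Y\oplus\Gamma\oplus T\oplus V=\widetilde Be\widetilde B.
\]
The quotient by this ideal is $G(T[1])$. Thus $B\loc G(N'[1])$ by lemma
\ref{lem:idempotent}.
\end{proof}

\section{Dg algebras of finite type}

A \emph{finite cell} dg algebra is a free graded algebra
$k\langle x_1,\dots,x_n\rangle$ with
$dx_j\in k\langle x_1,\dots,x_{j-1}\rangle$. A dg algebra is of \emph{finite
type} if it is a retract of a finite cell one in the homotopy category of dg
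algebras, and a dg category is of finite type if it is Morita equivalent to
such a dg algebra. To\"en and Vaqui\'e \cite[sec.\ 2]{TV} proved that dg
algebras of finite type are smooth, and that smooth dg algebras with finite
dimensional total cohomology are of finite type.

Let $C$ be a dg algebra and $\alpha:P\to C$ a map of bimodules, with $P$
K-flat on each side. Let $C[\alpha]$ be the tensor algebra $T_C(P[1])$, with
the differential which restricts to that of $\cone(\alpha)$ on $C\oplus P[1]$.
Replacing $P$ by a semi-free resolution does not change $C[\alpha]$ up to
quasi-isomorphism.

\begin{Lemma}
\label{lem:cell}
If $C$ is smooth and compactifiable and $P$ is a perfect bimodule, then
$C[\alpha]$ is compactifiable.
\end{Lemma}

\begin{proof}
The bimodule $N=\cone(\alpha)$ is perfect, so $G(N)$ is compactifiable by
proposition \ref{pro:glue}. It remains to show $G(N)\loc C[\alpha]$.

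For a $C$-module $M$, let $\alpha_M:P\Lot_CM\to M$ be the induced map. By the
universal property of the tensor algebra, $\D(C[\alpha])$ is the category of
$C$-modules $M$ equipped with a nullhomotopy of $\alpha_M$. On the other hand,
an object of $\D(G(N))$ is a morphism $a:M_1\to M_2$ of $C$-modules equipped
with a nullhomotopy of $a\alpha_{M_1}$. So $\D(C[\alpha])$ is equivalent to
the full subcategory where $a$ is invertible. The map $a$ is the action of
$1\in N$. Hence this subcategory is $K^\perp$, where $K$ is the cone of the
map $G(N)e_2\to G(N)e_1$ given by right multiplication by $1\in N$.
\end{proof}

\begin{Proposition}
\label{pro:type}
Every dg algebra $A$ of finite type is compactifiable.
\end{Proposition}

\begin{proof}
A finite cell dg algebra is built from $k$ by steps $C\mapsto C[\alpha]$ in
which $P$ is a shift of $C\otimes C$. Every stage is smooth, so finite cell dg
algebras are compactifiable by lemma \ref{lem:cell}.

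Take $A$ cofibrant. There are a finite cell dg algebra $C$ and maps $i:A\to C$
and $r:C\to A$ with $ri$ homotopic to the identity. Put $\varphi=ir$, and let
$C_\varphi$ be $C$ with its right action twisted by $\varphi$. This bimodule
is obtained from the diagonal by extending scalars along $\varphi\otimes 1$,
so it is perfect. Lemma \ref{lem:cell} with $\alpha=0$ shows that the derived
tensor algebra $C'$ of $C_\varphi$ is compactifiable.

The functor $C_\varphi\Lot_C-$ is left adjoint to the restriction functor
$\varphi^*=r^*i^*$. So $\D(C')$ is the category of pairs $(M,b)$ with $M$ in
$\D(C)$ and $b:M\to r^*i^*M$. Here $b$ is the action of $1\in C_\varphi$. The
pairs with $b$ invertible form $K^\perp$, where $K$ is the cone of right
multiplication by this element on $C'$.

Following Mather, consider the category of quadruples
\[
  \bigl(M\in\D(C),\quad Y\in\D(A),\quad
        Y\xrightarrow{\sim}i^*M,\quad M\xrightarrow{\sim}r^*Y\bigr).
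\]
Eliminating $Y$ identifies it with $K^\perp$. Eliminating $M$, and using
$i^*r^*\cong\id$, identifies it with the category of $A$-modules equipped with
an automorphism. The latter is $\D(A\otimes U)$ for $U=k[t,t^{-1}]$. Thus
$C'\loc A\otimes U$, and $A\otimes U$ is compactifiable.

Since $A$ is smooth, so is $A\otimes U$, and $P=A\otimes U\otimes U$ is a
perfect bimodule over it. Define
$\alpha(a\otimes f\otimes g)=a\otimes f(t-1)g$. By lemma \ref{lem:cell},
\[
  (A\otimes U)[\alpha]=A\otimes U\langle y\rangle,\qquad dy=t-1,
\]
is compactifiable, where $y$ is a free variable of degree $-1$. The
augmentation $U\langle y\rangle\to k$ with $t\mapsto 1$ has kernel
$(t-1)U\langle y\rangle\oplus yU\langle y\rangle$. As a complex, this is the
cone of the identity of $U\langle y\rangle$. So
$A\otimes U\langle y\rangle$ is quasi-isomorphic to $A$.
\end{proof}

It remains to remove the differential. The matrix algebra used for this is
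modelled on hereditary orders; cf.\ \cite{IL}.

\begin{Lemma}
\label{lem:ordinary}
If $B$ is small, then there are an ordinary finite dimensional algebra
$\Lambda$ and a finite localization $L:\D(\Lambda)\to\D(B)$ with
$L\Lambda\cong B$.
\end{Lemma}

\begin{proof}
Suppose that $H^jB=0$ for $j<-n$, and use induction on $n$. If $n=0$, then
take $\Lambda=H^0B$.

Let $n\geq 1$. Form the path object $B^0\oplus B\oplus B[-1]$ of the inclusion
$B^0\to B$. This is the square zero extension of $B^0\times B$ by $B[-1]$, on
which $B^0$ acts from the left and $B$ from the right, with the additional
differential $(a,b)\mapsto a-b$. Let $P$ be its truncation $\tau_{\leq 0}$.
Then $P$ is small, the projection $P\to B^0$ is a quasi-isomorphism, and the
projection $P\to B$ is surjective.

The kernel $I$ of $P\to B$ has $H^jI\cong H^{j-1}B$ for $j<0$. So the small dg
algebra
\[
  B'=\begin{pmatrix}P&I\\P&P\end{pmatrix}
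\]
has no cohomology in degrees $<-n+1$. If $e$ is the lower right idempotent,
then $eB'$ is free over $eB'e=P$, and
\[
  B'e\Lot_PeB'=\begin{pmatrix}I&I\\P&P\end{pmatrix}=B'eB'.
\]
The quotient by this ideal is $B$. Lemma \ref{lem:idempotent} gives a finite
localization $\D(B')\to\D(B)$ which sends $B'$ to $B$. Compose it with the one
given for $B'$ by induction.
\end{proof}

\begin{Theorem}
\label{thm:dg}
Let $A$ be a dg algebra of finite type over any field. There are a finite
dimensional algebra $\Lambda$ and a complex $K$ in $\Kb(\proj\Lambda)$ such
that
\[
  \D(A)\simeq K^\perp\subseteq\D(\Lambda),
\]
and $\per A$ is the idempotent completion of $\Kb(\proj\Lambda)/\thick(K)$.
The modules with finite dimensional total cohomology are sent into
$\Db(\fmod\Lambda)$.

In particular, every smooth and proper dg category embeds fully faithfully
into the bounded derived category of a finite dimensional algebra.
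\end{Theorem}

\begin{proof}
Proposition \ref{pro:type} and lemma \ref{lem:ordinary} give $\Lambda\loc A$.
The underlying complex of $RM$ is $\RHom_A(L\Lambda,M)$, and $L\Lambda$ is
perfect. So $RM$ has finite dimensional total cohomology if $M$ does. When $A$
is proper, this applies to all perfect modules.
\end{proof}

\section{Schemes}

Let $X$ be projective over $k$, with a very ample sheaf $\cO(1)$. By
\cite[sec.\ 3]{BVdB}, there is a dg algebra $A$ with $\D(\QCoh X)\simeq\D(A)$,
and the compact objects are the perfect complexes. So the terminology of the
previous sections applies to $\D(\QCoh X)$.

\begin{Lemma}
\label{lem:bundle}
Suppose that there is a finite localization $L:\D(B)\to\D(\QCoh X)$ with $B$
small. Then $B$ and $L$ can be chosen so that $LB$ is a vector bundle.
\end{Lemma}

\begin{proof}
The complex $\cP=LB$ is perfect. After shifting $L$, all derived fibres
$\cP\Lot k(x)$ have cohomology in degrees $[-m,0]$, for some $m\geq 0$. If
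$m=0$, then $\cP$ is a vector bundle. Let $m\geq 1$. We lower $m$ by a one
point extension followed by a mutation.

Take $\cE=\cO(n)$ with $n$ so large that the sheaves $\cH^j(\cP^\vee)(n)$ are
globally generated and have no higher cohomology. Then $\Ext^j(\cP,\cE)=0$ for
$j>m$, and
\begin{equation}
\label{equ:generate}
  \Ext^m(\cP,\cE)\otimes\cE^\vee\longrightarrow\cH^m(\cP^\vee)
\end{equation}
is surjective. The $B$-module $W=R\cE[m]$ has $H^jW=\Ext^{j+m}(\cP,\cE)$, so
it can be taken finite dimensional and in degrees $\leq 0$. Also,
$LW\cong\cE[m]$.

View $W$ as a $B$-$k$-bimodule, and form the small dg algebra $B_1=G(W)$. It
is the sum of the modules $P=(0,B)$ and $Q=(k,W)$, written as triples with the
structure map omitted. Define
\[
  L_1(M_1,M_2)=LM_2,
\]
so that $L_1P=\cP$ and $L_1Q\cong\cE[m]$. The right adjoint of $L_1$ sends
$\cF$ to $(\RHom_B(W,R\cF),R\cF)$. The counit is invertible, so this adjoint
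is fully faithful.

Let $\Loc(K)$ be the kernel of $L$, with $K$ perfect. The kernel of $L_1$ is
generated by $(0,K)$ and $(k,0)$. By \eqref{equ:Thomason}, there is a perfect
$B$-module $W'$ with $LW'\cong\cE[m]\oplus\cE[m+1]$. The unit
$W'\to W\oplus W[1]$ has its cone in $\Loc(K)$, and defines a map
$(0,W')\to Q\oplus Q[1]$. The cone $K'$ of this map is perfect, and agrees
with $(k,0)\oplus(k,0)[1]$ modulo $\Loc((0,K))$. So the kernel of $L_1$ is
generated by $(0,K)\oplus K'$, and $L_1$ is a finite localization.

Next, a basis of $\Hom(P,Q)=H^0W=\Ext^m(\cP,\cE)$ gives a triangle
\[
  P\longrightarrow Q^r\longrightarrow P'\longrightarrow P[1].
\]
The module $P\oplus Q=B_1$ has no positive self-extensions, and
$\Hom(Q^r,Q)\to\Hom(P,Q)$ is surjective. For $j>0$, the long exact sequences
therefore give
\[
  \Hom(Q,P'[j])=\Hom(P',Q[j])=\Hom(P',P[j+1])=0,
\]
and the last two imply $\Hom(P',P'[j])=0$. So $T=(P'\oplus Q)[-1]$ is a
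compact generator of $\D(B_1)$ without positive self-extensions. It is a
finite dimensional K-projective module, so $B_2=\tau_{\leq 0}\End(T)^{\op}$ is
small, and there is an equivalence $\D(B_2)\simeq\D(B_1)$ sending $B_2$ to
$T$.

Finally, $L_1T\cong\cP'\oplus\cE[m-1]$, where $\cP'$ is the fibre of
$\cP\to\cE^r[m]$. For each point $x$, the map
\[
  H^{-m}(\cP\Lot k(x))\longrightarrow\cE^r\otimes k(x)
\]
is dual to the fibre of \eqref{equ:generate} at $x$, so it is injective. Hence
the derived fibres of $L_1T$ have cohomology in degrees $[-m+1,0]$. Replace
$B$ by $B_2$ and repeat.
\end{proof}

\begin{Theorem}
\label{thm:main}
Let $X$ be a smooth projective scheme over any field. There are a finite
dimensional algebra $\Lambda$, a vector bundle $\cT$ on $X$ with a right
$\Lambda$-action, and a complex $K$ in $\Kb(\proj\Lambda)$, such that
$\RHom(\cT,-)$ gives equivalences
\[
  \D(\QCoh X)\simeq K^\perp
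  \quad\text{and}\quad
  \Db(\coh X)\simeq K^\perp\cap\Db(\fmod\Lambda).
\]
The left adjoint $\cT\Lot_\Lambda-$ identifies $\Db(\coh X)$ with the
idempotent completion of $\Kb(\proj\Lambda)/\thick(K)$.
\end{Theorem}

\begin{proof}
Write $\D(\QCoh X)\simeq\D(A)$. Then $\Db(\coh X)\simeq\per A$, and $A$ is
smooth with finite dimensional total cohomology, hence of finite type
\cite{TV}. Apply proposition \ref{pro:type}, then lemma \ref{lem:bundle}, and
then lemma \ref{lem:ordinary}. The result is a finite localization
$L:\D(\Lambda)\to\D(\QCoh X)$, where $\Lambda$ is a finite dimensional algebra
and $L\Lambda$ is a vector bundle.

Since $L$ preserves colimits, it is $\cT\Lot_\Lambda-$ for a complex $\cT$ of
quasi-coherent $\cO_X\otimes\Lambda^{\op}$-modules whose underlying complex is
$L\Lambda$. Its cohomology lies in degree $0$, so $\cT$ can be replaced by a
vector bundle with a right $\Lambda$-action. The right adjoint is
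$R=\RHom(\cT,-)$. This proves the first equivalence and the last assertion.

The functor $R$ sends $\Db(\coh X)$ into $\Db(\fmod\Lambda)$. Conversely,
suppose that $R\cF$ has finite dimensional total cohomology. Since
$\thick(\cT)=\per A$, the same is true of the $A$-module corresponding to
$\cF$. Such a module is perfect because $A$ is smooth, so $\cF$ is in
$\Db(\coh X)$.
\end{proof}

\begin{Remark}
\label{rmk:gldim}
If $\Lambda$ has finite global dimension, then each $\cF$ in $\Db(\coh X)$ is
the image under $L$ of the perfect complex $R\cF$. So $K_0(X)$ is a quotient
of $K_0(\proj\Lambda)$, and is finitely generated. Infinite global dimension
is therefore unavoidable in general.
\end{Remark}

\begin{Remark}
Let $X$ be a proper scheme in characteristic zero, with arbitrary
singularities. By \cite{KL}, its perfect complexes embed fully faithfully into
a smooth and proper dg category. By theorem \ref{thm:dg}, they embed into some
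$\Db(\fmod\Lambda)$. We do not know if the same holds for all of
$\Db(\coh X)$.
\end{Remark}

Recall that a coherent sheaf $\cF$ is \emph{$0$-regular} if
$H^j(X,\cF(-j))=0$ for $j>0$. This implies $H^j(X,\cF(a))=0$ for $j>0$ and
$a\geq 0$. Every bounded family of sheaves becomes $0$-regular after a twist.

\begin{Corollary}
\label{cor:moduli}
In theorem \ref{thm:main}, the bundle $\cT$ can be chosen so that
\[
  \Ext^j_X(\cF,\cG)\cong\Ext^j_\Lambda(\Hom(\cT,\cF),\Hom(\cT,\cG))
\]
for all $j$ and all $0$-regular $\cF$ and $\cG$, and so that $\Hom(\cT,-)$ is
an open immersion of the stack of $0$-regular sheaves into the stack of finite
dimensional $\Lambda$-modules.
\end{Corollary}

\begin{proof}
Resolve $\cT^\vee$ to the left by finite sums of sheaves $\cO(a)$. Replacing
$\cT$ by $\cT(-n)$ for large $n$ makes $a\geq 0$ in the first $\dim X$ terms.
The resolution is locally split, so remains exact when tensored with $\cF$.
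Dimension shifting gives $\Ext^{>0}(\cT,\cF)=0$ for $0$-regular $\cF$, and the
first claim follows.

For the second claim it suffices to consider families over a commutative
noetherian $k$-algebra $E$. By lemma \ref{lem:formal}(ii), the functor $R$
identifies $\D(\QCoh X_E)$ with $(K\otimes E)^\perp$, compatibly with base
change. It sends a flat family of $0$-regular sheaves to a
$\Lambda\otimes E$-module which is finitely generated projective over $E$. So
it gives a fully faithful morphism of stacks.

Let $M$ be any $\Lambda\otimes E$-module which is finitely generated
projective over $E$. The complex $\RHom_\Lambda(K,M)$ is perfect over $E$, so
its fibres vanish on an open subset of the base. There $M\cong RLM$, and $LM$
is perfect because $A$ is smooth. By properness of $X$, the local criterion of
flatness, and semicontinuity, the derived fibres of $LM$ are $0$-regular
sheaves on a further open subset, over which $LM$ is a flat family. This open
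subset represents the condition that $M$ comes from such a family.
\end{proof}

Finally, let $\widehat\Lambda$ be the repetitive algebra of $\Lambda$. Its
finite dimensional modules form a Frobenius category, and Happel
\cite[sec.\ II.4]{H} constructed a fully faithful triangle functor from
$\Db(\fmod\Lambda)$ to its stable category. Composition with theorem
\ref{thm:main} gives a fully faithful triangle functor
\[
  F:\Db(\coh X)\longrightarrow\underline{\fmod}\,\widehat\Lambda.
\]
Choose its values without projective summands, and let $\mathsf X$ consist of
the modules which are stably isomorphic to a value of $F$. Then $\mathsf X$
contains the projective modules and is closed under extensions, summands,
syzygies and cosyzygies. So it is a Frobenius category with stable category
$\Db(\coh X)$.

\begin{Corollary}
\label{cor:AR}
Suppose that $X$ is smooth and projective of pure dimension $d\geq 1$. Each
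indecomposable coherent sheaf $\cC$ gives an Auslander-Reiten sequence in
$\mathsf X$,
\[
  0 \rightarrow \Sigma^{d-1}F(\cC\otimes\omega) \longrightarrow B
    \longrightarrow F\cC \rightarrow 0,
\]
all of whose terms are finite dimensional.
\end{Corollary}

\begin{proof}
As in \cite[prop.\ 1.1]{J}, let $e\in\Ext^d(\cC,\cC\otimes\omega)$ be Serre
dual to a non-zero functional on $\End(\cC)$ which vanishes on the radical.
Then $e\neq 0$, and $ef=0$ for every morphism $f$ to $\cC$ in $\Db(\coh X)$
which is not a split epimorphism. The class
\[
  Fe\in\Ext^1_{\widehat\Lambda}(F\cC,\Sigma^{d-1}F(\cC\otimes\omega))
\]
defines a non-split sequence in $\mathsf X$ with indecomposable end terms.

Let $M\to F\cC$ be a morphism in $\mathsf X$ which is not a split epimorphism.
Since $F\cC$ is non-projective with local endomorphism ring, it is not a split
epimorphism in the stable category either. So it annihilates $Fe$, and lifts
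to $B$. Thus $B\to F\cC$ is right almost split. Its kernel has local
endomorphism ring, so the sequence is an Auslander-Reiten sequence.
\end{proof}

\end{document}
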